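\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\bs}{\backslash}
\newcommand{\one}{{\bf 1}}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rea}{Re}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notations}[lemma]{Notations}
\newtheorem{remarks}[lemma]{Remarks}
\newtheorem{examples}[lemma]{Examples}

\begin{document}

\title[Orlik blocks for symmetries]
{Orlik blocks for the symmetries of isolated quasihomogeneous singularities}
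\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Orlik conjectured in 1972 that the monodromy of an isolated quasihomogeneous singularity is conjugate over $\Z$ to its rational canonical form. Hertling and Mase proved this for invertible polynomials. We show that, for any isolated quasihomogeneous singularity, every quasihomogeneous symmetry of finite order has this property. The monodromy is one such symmetry. For a symmetry of an arbitrary isolated hypersurface singularity, we prove the property for the sum of two copies of the Milnor lattice, and for the lattice itself if the order is a prime power. The proofs use Reidemeister torsion, cyclotomic units and a description of the unit roots which are not eigenvalues.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{c1}

\noindent
The characteristic polynomial of an integer matrix of finite order determines its conjugacy class over $\Q$, but usually not over $\Z$. This paper finds the class over $\Z$ for matrices which come from symmetries of singularities. We first fix the terms, then state the conjecture which is the starting point, and then the results.

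\begin{definition}
Let $H$ be a $\Z$-lattice with an automorphism of finite order, regarded as a $\Z[T]$-module. Let $p_i$ be the product of those cyclotomic polynomials $\Phi_m$ whose $i$-th power divides the characteristic polynomial. In the terminology of \cite{HM22a}, $H$ has a {\it standard decomposition into Orlik blocks} if it is isomorphic to
$$H^{st}:=\bigoplus_{i\geq1}\Z[T]/(p_i).$$
\end{definition}

Let $f:(\C^n,0)\to(\C,0)$ have an isolated singularity. Its Milnor lattice $H_{Mil}$ is the reduced homology in degree $n-1$ of the Milnor fiber \cite{Mi68}. A {\it symmetry} is an automorphism $g$ of $(\C^n,0)$ of finite order with $f\circ g=f$. It acts on $H_{Mil}$. If $f$ is quasihomogeneous of degree 1 with weights $w_j\in(0,1)\cap\Q$, a symmetry is called {\it quasihomogeneous} if it preserves the grading. The symmetry $x_j\mapsto e^{2\pi iw_j}x_j$ induces the monodromy $h_{Mil}$.

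\begin{conjecture}\label{t1.2}
{\rm \cite[Conjecture 3.1]{Or72}} If $f$ is quasihomogeneous, then $(H_{Mil},h_{Mil})$ has a standard decomposition into Orlik blocks.
\end{conjecture}

Hertling and Mase proved this for chain type and cycle type singularities, building on \cite{OR77} and \cite{Co82}, and they showed that it passes to Thom--Sebastiani sums \cite[Theorem 1.3]{HM22a}, \cite{HM22b}. This covers the invertible polynomials and is the closest earlier work. We drop the restriction on the polynomial, and we replace the monodromy by an arbitrary quasihomogeneous symmetry.

\begin{theorem}\label{t1.3}
Let $g$ be a symmetry of an isolated hypersurface singularity $f$.

(a) If $f$ and $g$ are quasihomogeneous, then $(H_{Mil},g)$ has a standard decomposition into Orlik blocks.

(b) For arbitrary $f$ and $g$, the pair $(H_{Mil}\oplus H_{Mil},g\oplus g)$ has such a decomposition.

(c) For arbitrary $f$, the pair $(H_{Mil},g)$ has such a decomposition if the order of $g$ is a prime power.
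\end{theorem}

Part (a) contains Conjecture \ref{t1.2}. It also applies to all powers of the monodromy, to all diagonal symmetries, to symmetries which permute variables of equal weight, and to all linear symmetries of a nonsingular form.

Section \ref{c3} reduces the theorem to a statement at each prime number and to the freeness of certain determinant modules. Section \ref{c4} proves the first statement and expresses the determinant modules by Reidemeister torsions. Section \ref{c5} computes the squares of these torsions, which gives (b) and (c). Part (a) needs square roots. They are constructed in section \ref{c8} from Theorem \ref{t7.3}, which explains when a unit root fails to be an eigenvalue. That theorem is prepared in section \ref{c6}. Section \ref{c9} contains remarks and an open question.

\section{Notations and the chain complex of a symmetry}\label{c2}

\begin{notations}
(i) $v_p$ is the $p$-adic valuation, and $\mu_t$ is the group of $t$-th unit roots. We write $x\doteq y$ if $x\in\Q^*y$. We fix $d\in\N$ with $g^d=1$. The letters $e,h,m$ denote divisors of $d$, and $\zeta$ is a unit root of order $m$.

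(ii) $m\bs t$ is the product of those $p^{v_p(m)}$ which do not divide $t$. Thus
$$m\mid\lcm(t,h)\iff (m\bs t)\mid h\iff (m\bs h)\mid t.$$

(iii) A map $\phi$ from the divisors of $d$ to an abelian group can be written uniquely as $\phi(m)=\sum_{h:\,m|h}\phi^\circ(h)$. We put $\phi_e(m):=\sum_{h:\,m|h|e}\phi^\circ(h)$. If $1<p^l\mid d$ and $e$ is the largest divisor of $d$ with $p^l\nmid e$, then
\begin{equation}\label{2.1}
\phi_e(m)=\phi(m)-\phi(\lcm(m,p^l)).
\end{equation}
\end{notations}

Choose coordinates on $V=\C^n$ in which $g$ multiplies $x_j$ by $e^{2\pi is_j/t_j}$, with $\gcd(s_j,t_j)=1$. In the situation of part (a) they can be chosen quasihomogeneous. Let $G=\Z/d\Z$ act by $g$. The fixed space $V_e$ of $g^e$ has the coordinates $x_j$ with $t_j\mid e$. Let $n_e$ be its dimension, and put
$$N(m):=|\{j\ :\ m\mid t_j\}|,\qquad\varepsilon:=(-1)^n.$$
The derivatives of $f$ normal to $V_e$ vanish on $V_e$. So $f_e:=f|_{V_e}$ has an isolated singularity, and all that is said about $f$ applies to $f_e$, with the same $d$.

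Let $\Sigma$ be a small sphere around 0. By Milnor's fibration theorem, the sets $\Sigma_\pm:=\{x\in\Sigma:\pm\Rea f\geq0\}$ are manifolds with boundary, and their interiors are equivariantly products of the Milnor fiber with an interval. The family $e^{i\theta}f$ shows that $\Sigma_+$ and $\Sigma_-$ are equivariantly diffeomorphic. Smooth equivariant triangulations exist, extend from the boundary, and are unique up to equivariant subdivision \cite{Il78}. Fix one of $\Sigma$ in which $\Sigma_\pm$ are subcomplexes and each simplex is fixed pointwise by its stabilizer.

Let $C$ be the augmented chain complex of $\Sigma_+$, shifted up by one. It is a complex of $\Z[T]$-modules, where $T$ acts as $g$. Its only homology is $H:=H_{Mil}$, in degree $n$. The cells fixed by $g^e$ span the corresponding complex $C_e$ of $f_e$. Let $\nu(h)$ be the alternating number of orbits of cells of length $h$, and put
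$$\chi(\zeta):=\chi(m):=\sum_{h:\,m|h}\nu(h),\qquad
\nu(m,k):=\sum_{h:\,\gcd(h,m)=k}\nu(h).$$
The corresponding data of $f_e$ are $N_e$, $\chi_e$ and $\nu_e(m,k)$. The number $(-1)^{n_e}\chi_e(m)$ is the multiplicity of the eigenvalue $\zeta$ for $f_e$. So \eqref{2.1} gives
\begin{equation}\label{2.2}
(-1)^{N(p^l)}\bigl(|\chi(m)|-|\chi(\lcm(m,p^l))|\bigr)\geq0 .
\end{equation}
For the monodromy, this is the inequality behind \cite[Theorem 12.1]{HM22a}.

Choose one oriented cell in each orbit. The chosen cells with orbit length divisible by $m$ form a basis of $C\otimes_{\Z[T]}\Q(\zeta)$. Its alternating determinant is an element
$$\delta(\zeta)\in(\det H_m)^{\varepsilon},\qquad H_m:=H\otimes_{\Z[T]}\Q(\zeta).$$
If $\chi(m)=0$, this is a number $\tau(\zeta)\in\Q(\zeta)^*$, the {\it Reidemeister torsion}. A differential $\lambda$ from degree $i$ to degree $i-1$ contributes $\lambda^{(-1)^i}$. The torsion for $f_e$ is called $\tau_e(\zeta)$. It is 1 if $m\nmid e$. Torsions are multiplicative in filtrations, and their absolute values are invariant under subdivision \cite{Mi66}.

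\section{When does a lattice have a standard decomposition?}\label{c3}

\noindent
Here $H$ is any lattice with $T^d=1$. Let $S$ be a set of divisors of $d$ on which $\dim H_m$ has a constant value $j$. Denote by $L_S$ the image of $\bigwedge^j_{\Z[T]}H$ in $\prod_{m\in S}\bigwedge^jH_m$. The next lemma combines the usual description of a genus (see \cite{Ja68}) with the argument that Swan modules of cyclic groups are free \cite{Sw60}.

\begin{lemma}\label{t3.1}
$H\cong H^{st}$ holds under the following two conditions.

(i) $H\otimes\Z_p\cong H^{st}\otimes\Z_p$ for each prime number $p$.

(ii) For each $j\geq1$ and $S=\{m:\dim H_m=j\}$ there are $b_m\in\bigwedge^jH_m$ such that each $L_S\otimes\Z_p$ has a generator $(q_{m,p}b_m)_{m\in S}$ with $q_{m,p}\in\Q^*$.
\end{lemma}

{\bf Proof:} First we show that $L_S$ has one generator. For almost all $p$ we can take $q_{m,p}=1$. After rescaling the $b_m$, all $q_{m,p}$ are $p$-adic units. Then $(b_m)$ generates at each $p\nmid d$. Choose $r_m\in\N$ close to $q_{m,p}$ for all $p\mid d$, so that $(r_mb_m)$ generates at these $p$. By M\"obius inversion $r_m=\prod_{h:\,m|h}a_h/a_h'$ with $a_h,a_h'\in\N$ prime to $d$. The element
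$$U:=\prod_h\frac{1+T^h+\dots+T^{(a_h-1)h}}{1+T^h+\dots+T^{(a_h'-1)h}}$$
is a unit of $\Z_p[T]/(T^d-1)$ for $p\mid d$, and $U(\zeta)/r_m$ is a unit of $\Z[\zeta]$. So $(r_mb_m/U(\zeta))$ generates $L_S$ at all primes.

Now identify $H\otimes\Q$ with $H^{st}\otimes\Q$ so that the modules $L_S$ agree. By (i), there are automorphisms $\alpha_p$ of $H\otimes\Q_p$ which map $H^{st}\otimes\Z_p$ to $H\otimes\Z_p$, almost all equal to 1. On the set $S$ with value $j$, the determinants of $\alpha_p$ are the values of a unit $u_j$ of the semilocal ring $\Z_p[T]/(T^d-1)$. The automorphism ${\rm diag}(u_1,u_2/u_1,u_3/u_2,\dots)$ of $H^{st}\otimes\Z_p$ has the same determinants. So we can suppose that all determinants of all $\alpha_p$ are 1. By strong approximation, $\prod_mSL(H_m)$ is dense in its group of finite adelic points. Hence one of its elements maps $H^{st}$ to $H$. \hfill$\Box$

\section{The Milnor lattice at one prime number}\label{c4}

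\begin{definition}
(a) $\CC$ is the free abelian group, written multiplicatively, on symbols $[i]$ with $i\in\Z/d\Z$. Its elements are evaluated by $[i](\zeta):=1-\zeta^i$ if $\zeta^i\neq1$, and $[i](\zeta):=1$ otherwise.

(b) For $P\in\CC$ and $k\mid m$, the number $\kappa_{m,k}(P)$ is the sum of the exponents in $P$ of the symbols $[i]$ with $\gcd(i,m)=k$. The divisor $k$ of $m$ is {\it essential} if $k\neq m$ and $v_2(k)\neq v_2(m)-1$.

(c) Put $Q(m):=\prod_h[h]^{\lceil N(m\bs h)/2\rceil\,\nu(h)}$, so that
\begin{equation}\label{4.1}
\kappa_{m,k}(Q(m))=\lceil N(m\bs k)/2\rceil\cdot\nu(m,k).
\end{equation}

(d) A {\it $p$-line} is a nonempty set $\LL$ of divisors $m_0p^i$ of $d$, with fixed $m_0$ prime to $p$. Its largest element is called $m^*$. A {\it unit on} $\LL$ is a unit of $\Z_p[T]/(\prod_{m\in\LL}\Phi_m)$.
\end{definition}

\begin{lemma}\label{t4.2}
Let $\LL$ be a $p$-line. Suppose $\kappa_{m^*,k}(P)=0$ for all essential $k$ for which $m^*/k$ is a power of $p$. Then there is a unit $U$ on $\LL$ with $P(\zeta)\doteq U(\zeta)$ for $m\in\LL$.
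\end{lemma}

{\bf Proof:} If $m_0\nmid i$, then $1-T^i$ is a unit on $\LL$. Otherwise let $k=\gcd(i,m^*)$. For $k=m^*$ the symbol $[i]$ has the value 1. For $k\neq m^*$ write $i=ka$ with $a\in\N$ prime to $p$. Then $[i](\zeta)/[k](\zeta)$ is, up to a rational factor, the value of the unit $(T^{ka}-1)/(T^k-1)$. Finally, the symbol $[m^*/2]$ has rational values if $p=2$. \hfill$\Box$

\begin{theorem}\label{t4.3}
(a) $H\otimes\Z_p\cong H^{st}\otimes\Z_p$ for each prime number $p$.

(b) Let $\chi$ be constant on the $p$-line $\LL$. Let $l=v_p(m^*)$, and let $e$ be as in \eqref{2.1}, so that $\chi_e$ vanishes on $\LL$. (If $l=0$, read $\tau_e=1$.) Then $L_\LL\otimes\Z_p$ has a generator $\lambda$ with
$$\delta(\zeta)\doteq\tau_e(\zeta)\cdot Q(m^*)(\zeta)\cdot\lambda(\zeta)^\varepsilon\qquad\text{for }m\in\LL .$$
If $\chi$ vanishes on $\LL$, then $\lambda$ is a unit on $\LL$.
\end{theorem}

{\bf Proof:} (a) Write $d=d_0p^a$ with $p\nmid d_0$. Let $\zeta_0\in\overline\Q_p$ have order $m_0\mid d_0$, and put $A_k:=\Z_p[\zeta_0][y]/(y^{p^k}-1)$. The ring $\Z_p[T]/(T^d-1)$ is a product of such local rings $A_a$, with $y=T^{d_0}$. Let $D_k$ be the corresponding factor of $C_{d_0p^k}\otimes\Z_p$. Its homology $M_k$ is torsion free and lies in one degree $n^{(k)}$. If $n^{(k)}=n^{(k-1)}$, then $D_k=D_{k-1}$.

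Otherwise $D_k/D_{k-1}$ is a complex of free $A_k$-modules with torsion free homology in the degrees from $n^{(k-1)}+1$ to $n^{(k)}$. It is the sum of a contractible complex and a minimal complex $F$. The lowest term of $F$ carries homology by Nakayama's lemma. The highest term carries homology modulo $p$, because the differential kills its socle. So $F$ lies in the same range of degrees, and
$$0\to M_k\to F_{n^{(k)}}\to\dots\to F_{n^{(k-1)}+1}\to M_{k-1}\to0$$
is exact. Thus $F$ is the beginning of the minimal resolution of $M_{k-1}$, plus a free summand in the top degree.

For $K\subset\{0,\dots,k\}$ put $\Psi_K:=\prod_{i\in K}\Phi_{p^i}(y)$. The first syzygy of $A_k/\Psi_K$ is the module of the same kind for the complement of $K$. The module $M_0$ is free. By induction, $M_k$ is a sum of modules $A_k/\Psi_K$ whose sets $K$ are totally ordered by inclusion. For $k=a$ this is (a). The sets $K$ are determined by the multiplicities of the eigenvalues. So they depend on $m_0$, but not on $\zeta_0$.

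(b) The element $\delta(\zeta)$ is the product of $\tau_e(\zeta)$ and the determinants of the cell bases of $D_k/D_{k-1}$ for $k\geq l$ (with $D_{-1}=0$). If we use instead the bases of the complexes $F$, the product changes by a unit on $\LL$.

One syzygy step starts with a generator $v$ of a summand $A_k/\Psi$ in some degree $i$. It adds a basis vector $v'$ with $\partial v'=v$, and the new generator is $\Psi v'$. If $\Psi(\zeta)=0$, then $v$ and $v'$ cancel at $\zeta$. Otherwise the step contributes the new generator and the factor $\Psi(\zeta)^{(-1)^i}$. The factors $\Phi_{p^i}(y)$ with $i>l$ have the value $p$. So summands which first appear in some $M_k$ with $k\geq l$ contribute only rational factors.

A summand of $M_{l-1}$ with set $K$ has $\Psi_K(\zeta)\neq0$, because $\chi_e$ vanishes on $\LL$. It goes through $N(p^l)$ steps. Up to powers of $p$, the steps with odd number contribute $\Psi_K(\zeta)^{(-1)^{n_e}}$, and the others contribute 1. Therefore the total factor is
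$$\prod_{i<l}\Phi_{p^i}(\zeta^{d_0})^{\lceil N(p^l)/2\rceil\chi_e(m_0p^i)}
\doteq\prod_{i<l}[d_0p^i](\zeta)^{\lceil N(p^l)/2\rceil\nu(m^*,m_0p^i)} .$$
None of the rational factors depends on $\zeta_0$. The generators of $M_a$ which do not vanish at $\zeta$ are the same for all $m\in\LL$, and their exterior product generates $L_\LL$ at this place. Now apply \eqref{4.1} and Lemma \ref{t4.2}. \hfill$\Box$

\section{The torsions, and the proof of Theorem \ref{t1.3} (b) and (c)}\label{c5}

\noindent
For each $j$ and $h$ choose $i(j,h)\in\Z/d\Z$ with $\gcd(i(j,h),d)=h$ and $i(j,h)s_j\equiv\gcd(t_j,h)\bmod t_j$. Then $g^{i(j,h)}$ is the smallest rotation of the $x_j$-axis in the group $\langle g^h\rangle$. Put
$$\rho_j(m):=\prod_{h:\ m|\lcm(t_j,h)}[i(j,h)]^{\nu(h)},\qquad\rho(m):=\prod_j\rho_j(m).$$
Then $\rho_e(m)$ is the same product for $f_e$, and
\begin{equation}\label{5.1}
\kappa_{m,k}(\rho_e(m))=N_e(m\bs k)\cdot\nu_e(m,k).
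\end{equation}
The next lemma is Milnor's duality \cite{Mi62} with a correction for the isotropy. Such corrections were studied by L\"uck \cite{Lu93}.

\begin{lemma}\label{t5.1}
If $\chi(m)=0$, then $|\tau(\zeta)|^2\doteq|\rho(m)(\zeta)|$.
\end{lemma}

{\bf Proof:} For $\zeta=1$ both sides are rational. Let $\zeta\neq1$. Write $\theta(X)$ for the absolute value of the torsion at $\zeta$ of a $G$-complex $X$. Let $\theta_h$ be this number for the pair (ball, sphere) in $V$, with the group $\langle g^h\rangle$. If $\zeta^h=1$, we take the orientation class as basis of the homology, and $\theta_h$ is rational. Otherwise filter by the coordinate subspaces. A torus of dimension at least 2 with a nontrivial character has torsion of absolute value 1. The $x_j$-axis contributes $1-\zeta^{i(j,h)}$ if $m\mid\lcm(t_j,h)$, and nothing otherwise. So $|\rho(m)(\zeta)|\doteq\prod_h\theta_h^{\nu(h)}$.

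The complexes of $\Sigma$ and $\Sigma_\pm$ are acyclic at $\zeta$, and
$$\theta_1^{-1}=\theta(\Sigma)=\theta(\Sigma_-)\,\theta(\Sigma_+,\partial\Sigma_+),\qquad
\theta(\Sigma_\pm)=|\tau(\zeta)|^{-1}.$$
Filter the barycentric subdivision of $(\Sigma_+,\partial\Sigma_+)$ by the dimension of the dual cells. The first page is the cochain complex of $\Sigma_+$. Up to rational rescalings, its matrices are the conjugate transposes of those of the chain complex. As $\dim\Sigma$ is odd, it contributes $\theta(\Sigma_+)$. The dual cell of a simplex $\sigma$ with orbit length $h$ is equivariantly a ball or half ball in a representation $W$ of $\langle g^h\rangle$ with $W\oplus\R^{\dim\sigma+1}\cong V$. So this orbit contributes $\theta_h$ with the exponent $(-1)^{\dim\sigma+1}$, which is its sign in $\nu(h)$. The remaining factor $\theta_1$ belongs to the cell of $C$ in degree 0. Together, $|\tau(\zeta)|^2\doteq\prod_h\theta_h^{\nu(h)}$. \hfill$\Box$

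\medskip
Absolute values turn out to be enough.

\begin{theorem}\label{t5.2}
Let $c\in\{1,2\}$, and let $m\mapsto P(m)\in\CC$ be a map. Suppose that for all $e,m$ with $\chi_e(m)=0$ and all essential $k\mid m$\begin{equation}\label{5.2}
|P_e(m)(\zeta)|^2\doteq|\rho_e(m)(\zeta)|^{c},\qquad
2\kappa_{m,k}(P_e(m))=c\,\kappa_{m,k}(\rho_e(m)).
\end{equation}
Then there is a map $m\mapsto E(m)\in T^\Z$ with
$$\tau_e(\zeta)^c\doteq P_e(m)(\zeta)\,E_e(m)(\zeta)\qquad\text{whenever }\chi_e(m)=0 .$$
\end{theorem}

{\bf Proof:} We choose $E^\circ(e)$ by induction on $e$. Start with $E^\circ(e)=1$, and let $\xi_m$ be the quotient of the two sides, for $m$ in $Z:=\{m\mid e:\chi_e(m)=0\}$.

Let $\LL\subset Z$ be a $p$-line and $l=v_p(m^*)$. If $l>0$ and $N_e(p^l)$ is odd, then $\chi_e(m_0p^i)=0$ for $i\leq l$ by \eqref{2.2}. So the rounding in \eqref{4.1} has no effect for $f_e$ at the divisors $m_0p^i$ of $m^*$. Apply Theorem \ref{t4.3} (b) to $f_e$, and use \eqref{2.1}, \eqref{5.1}, \eqref{5.2}, Lemma \ref{t4.2} and the induction hypothesis. This gives a unit $U$ on $\LL$ with
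\begin{equation}\label{5.3}
\xi_m\doteq U(\zeta)\qquad\text{for }m\in\LL .
\end{equation}
The lines $\{m\}$, for all $p$, show that $\xi_m$ is a rational multiple of a unit of $\Z[\zeta]$. By Lemma \ref{t5.1}, $|\xi_m|^2$ is rational. So this unit and all its conjugates have absolute value 1. Thus $\xi_m\doteq\zeta^{k_m}$ for some $k_m\in\Z$.

Now take $\LL=\{m,m^*\}$ with $m<m^*$. The number $\Phi_{m^*}(\zeta)$ is divisible by $p$. So by \eqref{5.3} the unit root $\eta=\zeta^{k_m-k_{m^*}}$ is congruent to a rational integer modulo $p\Z[\zeta]$. For odd $p$ this gives $\eta^2=\eta/\overline\eta\equiv1$, and for $p=2$ it gives $\eta\equiv1$. In both cases $\eta=\pm1$. Hence $2k_m\equiv2k_{m^*}\bmod m$.

By \eqref{2.2}, each $p$ has an exponent $i_p\leq v_p(e)$ such that replacing $v_p(m)$ by $i_p$ never increases $|\chi_e(m)|$. Let $m,m'\in Z$ and let $r$ be a prime number. Make these replacements in $m$ and $m'$ for all $p\neq r$, one after the other. We stay in $Z$ and end on one $r$-line. So $2k_m\equiv2k_{m'}$ modulo the $r$-part of $\gcd(m,m')$. By the Chinese remainder theorem there is $k\in\Z$ with $2k\equiv2k_m\bmod m$ for all $m\in Z$. Put $E^\circ(e):=T^k$. \hfill$\Box$

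\medskip
In the following proofs $S$ is a set as in Lemma \ref{t3.1} (ii), and $\chi_S$ is the value of $\chi$ on it. The module $L_S\otimes\Z_p$ is the product of the modules $L_\LL\otimes\Z_p$ for the maximal $p$-lines $\LL\subset S$.

\medskip
{\bf Proof of Theorem \ref{t1.3} (b):} Theorem \ref{t5.2} applies with $c=2$ and $P=\rho$. Put $\beta(k):=\chi(k)-\chi_S$ if $|\chi(k)|<|\chi_S|$, and $\beta(k):=0$ otherwise. Put $B:=\prod_h[h]^{\beta^\circ(h)}$. Let $\LL\subset S$ be a $p$-line and $k=m_0p^i<m^*$. By \eqref{2.2}, the number $\kappa_{m^*,k}(B)=\beta(k)-\beta(pk)$ is $\nu(m^*,k)$ if $N(m^*\bs k)$ is odd, and 0 if it is even. So Lemma \ref{t4.2} applies to $\rho(m^*)B/Q(m^*)^2$. By \eqref{2.1} and Theorem \ref{t4.3} (b), the elements
$$\delta(\zeta)^2\big/\bigl(\rho(m)(\zeta)\,E(m)(\zeta)\,B(\zeta)\bigr),\qquad m\in\LL,$$
agree with $\lambda(\zeta)^{2\varepsilon}$ up to a unit on $\LL$ and rational factors. Lemma \ref{t3.1} applies to $H\oplus H$. \hfill$\Box$

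\medskip
{\bf Proof of Theorem \ref{t1.3} (c):} Let $d$ be a power of $p$. Then $S$ is a $p$-line. With $e$ as in Theorem \ref{t4.3} (b), define $b_m$ by $b_m^\varepsilon=\delta(\zeta)/(\tau_e(\zeta)Q(m^*)(\zeta))$. That theorem gives condition (ii) of Lemma \ref{t3.1} at $p$. Applied to $f$ and $f_e$ with $l=0$, it gives the condition at all other primes. \hfill$\Box$

\section{Monomials which force an eigenvalue}\label{c6}

\noindent
From now on $f$ and $g$ are quasihomogeneous.

\begin{definition}
(a) The {\it degree} of a variable is $\deg x_j:=(w_j,s_j/t_j)\in\Q\times\Q/\Z$. A monomial is {\it admissible} if its degree is $\one:=(1,0)$. Monomials are identified with their exponent vectors.

(b) Let $R$ be a set of variables. Let $\sigma$ be a set of admissible monomials in them which is a basis of $\Q^R$. The finite group of diagonal maps of $\C^R$ which fix these monomials is called $G_\sigma$. A {\it block} is a nonempty set $Y\subset R$ whose variables occur in only $|Y|$ monomials of $\sigma$. The subgroup of $G_\sigma$ which fixes all variables outside $Y$ is called $K_Y$.
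\end{definition}

The proof of the next lemma uses the coefficients of the Gamma series of Gelfand, Zelevinsky and Kapranov \cite{GZK89}.

\begin{lemma}\label{t6.2}
Let $R$ be obtained from the set of all variables by removing disjoint pairs $\{y_i,x_i\}$ with admissible monomials $y_i^{a_i}x_i$. Let $\sigma$ be as above. Let $\beta$ be a character of $G_\sigma$ which is nontrivial on $K_Y$ for each minimal block $Y$. Then $\chi(\zeta)\neq0$ for $\zeta=\beta(g|_{\C^R})$.
\end{lemma}

{\bf Proof:} The character $\beta$ is a coset $U$ of $\Z\sigma$ in $\Z^R$. Write $u=\sum_{a\in\sigma}b_a(u)a$ for any vector $u$, and let $e_j$ be the unit vectors. For $I\subset R$ let $U_I$ consist of the $u\in U$ which are positive outside $I$. Let $\epsilon_j$ be a variable for $j\in I$, and 0 for $j\notin I$. An {\it $I$-solution} is a nonzero map $\Lambda:U_I\to\C[[\epsilon]]$ with
\begin{equation}\label{6.1}
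(u_j+\epsilon_j)\Lambda(u)+\sum_{a\in\sigma}a_j\Lambda(u+a)=0
\end{equation}
for all $j\in R$ and $u\in U$ such that $u+e_j$ is positive outside $I$. Terms with coefficient 0 are omitted. An $R$-solution is $\prod_a\Gamma(1-b_a(u+\epsilon))^{-1}$.

Let $I\neq R$. There is an $a\in\sigma$ with $\supp a\not\subset I$ such that $b_a(u+\epsilon)$, for $u\in U$, is not a constant integer. Otherwise the monomials supported in $I$ would span $\Q^I$, and $U\subset\Q^I+\Z\sigma$. Then $Y=R-I$ would be a block with $\beta|_{K_Y}=1$.

Put $I':=I\cup\supp a$, and take an $I'$-solution. For one $j\in I'-I$ after the other, divide it by the highest possible power of $\epsilon_j$ and set $\epsilon_j=0$. The result $\Lambda$ is not zero, and \eqref{6.1} gives $\Lambda(u+a)=-b_a(u+\epsilon)\Lambda(u)$ on $U_{I'}$. So $\Lambda$ does not vanish on $U_I$, and its restriction is an $I$-solution. By descending induction, an $\emptyset$-solution exists. Extend it by 0 to $\N^R$.

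For a monomial $y^ax$, a solution on $\N^2$ is given by $\Lambda(ak,k)=(-1)^k(k-1)!$ and 0 elsewhere. The product of all these solutions defines a linear form $x^u\,dx/x\mapsto\Lambda(u)$ on the polynomial $n$-forms. It is nonzero on some form $\omega$ on which $g$ acts by $\zeta$. By \eqref{6.1}, it kills the image of $d+df'\wedge$, where $f'$ is the sum of the $y_i^{a_i}x_i$ and the monomials in $\sigma$.

Let $f_c$ be the sum of all admissible monomials with indeterminate coefficients $c$, and write $f'=f_{c'}$. The linear form $\Lambda(e^{f_c-f'}\,\cdot\,)$ has values in $\C[[c-c']]$, is nonzero on $\omega$, and kills the image of $d+df_c\wedge$. So $\omega$ is not in this image over $\C(c)$.

By Wall's theorem \cite{Wa80}, the $G$-module $\Omega^n/df\wedge\Omega^{n-1}$ is isomorphic to the reduced cohomology of the Milnor fiber. Suppose $\chi(\zeta)=0$. Then $df\wedge$ is surjective on the $\zeta$-part in each weighted degree, and so is $df_c\wedge$ over $\C(c)$. By induction on the weighted degree, $\omega$ lies in the image of $d+df_c\wedge$. This is a contradiction. \hfill$\Box$

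\medskip
The parity condition in the next lemma is of the same kind as the one in Brieskorn's graph criterion \cite{Br66}.

\begin{lemma}\label{t6.3}
Consider inside a finite abelian group a cyclic subgroup $G$ with a character $\zeta$, and a direct product $K=\prod_YK_Y$ of cyclic groups. Suppose that no $K_Y$ lies in $\ker\zeta$. In each of the following cases, $\zeta$ has an extension which is nontrivial on all $K_Y$.

(i) $K\cap G$ has odd order.

(ii) $K$ contains the involution $\iota$ of $G$, the $c$ factors in which $\iota$ has a nontrivial component have order 2, and $\zeta(\iota)=(-1)^c$.

(iii) $K$ contains $\iota$, one of these factors has order $>2$, and all $K_Y\cap G$ are trivial.
\end{lemma}

{\bf Proof:} Factors contained in $G$ can be omitted. We extend $\zeta$ from $\Delta:=K\cap G$ to $K$, separately on the Sylow subgroups. For a prime $p$ choose $Y_0$ so that $\Delta_p$ maps injectively to $K_{Y_0,p}$. The characters of the other $K_{Y,p}$ can be chosen freely, and we take them nontrivial if $K_{Y,p}\neq1$. Then the character of $K_{Y_0,p}$ is prescribed on the image of $\Delta_p$. It can be made nontrivial if this image is a proper subgroup, or if the image of $\Delta_p$ in another factor has order at least 3.

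For odd $p$ one of these two conditions holds unless $K_{Y_0,p}\subset G$. This settles all factors whose odd part is not in $G$. The other factors have even order. In the cases (i) and (ii), all nontrivial $K_{Y,2}$ can be given nontrivial characters. In case (iii), $\Delta_2$ injects into at least two factors. Take as $K_{Y_0}$ one of them with order $>2$. If both conditions fail, then $|K_{Y_0,2}|=2$, and $Y_0$ has been settled by its odd part. \hfill$\Box$

\section{Which unit roots are not eigenvalues?}\label{c7}

\noindent
Regard $\chi$ as an element of the rational group ring of the unit roots, and let $\Lambda_t$ be the sum of the elements of $\mu_t$. The formula of Milnor and Orlik \cite{MO70} for the Milnor number gives $\sum_{h|e}h\nu(h)=\prod_{t_j|e}(1-1/w_j)$. Hence
$$\chi=\prod_j\Bigl(1-\frac{\Lambda_{t_j}}{w_jt_j}\Bigr).$$
We call this product the {\it class} of a family of degrees. For a variable $x$ we write $w_x$ and $t_x$.

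\begin{definition}
(a) A {\it dual pair} consists of two degrees with sum $\one$. Its class is 1.

(b) A {\it hook} $(y,x)$ with exponent $a\geq2$ is a pair with $a\deg y+\deg x=\one$ and $t_y=at_x$. Its class is $1+(\Lambda_{t_y}-\Lambda_{t_x})/(w_xt_x)$.

(c) A family is {\it full} if its class is not 0, its coefficients have one sign, and at most one coefficient on $\mu_t$ vanishes. Here $t$ is the least common multiple of the $t_j$ in the family.

(d) A variable $u$ is a {\it pointer} of $z$ if some $z^au$ is admissible. Here $u=z$ is allowed. A symmetry in $G$ which moves $u$ also moves $z$.
\end{definition}

Graphs of pointers are a standard tool, see \cite{KS92}, \cite{HK12}. The partial derivatives of $f$ have only one common zero on each coordinate subspace. This gives Kouchnirenko's condition \cite{Ko76}:
\begin{itemize}
\item[(K)] For each set $J$ of variables, there are at least $|J|$ variables $v$ such that $qv$ is admissible for some monomial $q$ in $J$.
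\end{itemize}

\begin{examples}\label{t7.2}
(i) A {\it cycle} of pointers with weights $<1/2$ belongs to a singularity of cycle type, or to some $x^a$. All its $t_j$ are equal, and its class is $1+c\Lambda_t$ with $c\neq0$. So it is full. The same holds for the singularity $x^2$.

(ii) Let $a\geq3$ be odd and $b=a+2$. An {\it exceptional family} consists of three hooks $(z,x)$, $(y,x)$, $(y',x')$ with exponents $a,2,2$ in five variables, where $x^b$ and $x'^a$ are admissible, $t_x=b$ and $t_{x'}=a$. Its class is
$$1-a\Lambda_{ab}-(\Lambda_2-1)(2\Lambda_{ab}-\Lambda_a-\Lambda_b).$$
On $\mu_{2ab}$ it vanishes only at $-1$. So the family is full.
\end{examples}

\begin{theorem}\label{t7.3}
After adding and removing dual pairs, the family of degrees of $(f,g)$ is a disjoint union of hooks and full families. All orders $t$ which are used divide $\lcm(t_1,\dots,t_n)$.
\end{theorem}

{\bf Proof:} We use induction on the sum of $n$ and the Milnor number, and we let $G$ act faithfully. We can assume the following.
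\begin{itemize}
\item[(A1)] All weights are $<1/2$.
\item[(A2)] The set of variables moved by a nontrivial subgroup of $G$ is never a disjoint union of hooks, cycles and exceptional families.
\item[(A3)] No element of $G$ moves exactly one variable.
\end{itemize}
If (A1) fails, $f$ has a quadratic term, and the graded equivariant splitting lemma removes a dual pair or a square. If (A2) fails, restrict $f$ to the fixed space. If a subgroup of order $a>1$ moves only $y$, then $f$ is a polynomial in $y^a$, and $aw_y<1$ by (A2). With $y^a$ as a new variable, $f$ has an isolated singularity with smaller Milnor number. Put $\deg x:=\one-a\deg y$. Then $(y,x)$ is a hook and $(y^a,x)$ is a dual pair, so the induction hypothesis applies.

We will show that now $\chi$ vanishes at no character of $G$, so that the whole family is full. Suppose $\chi(\zeta)=0$.

\medskip
{\bf Step 1: The involution.} Choose a pointer for each variable. The resulting monomials form a basis $\sigma$. Indeed, a linear form $\xi$ which kills $z^au$ satisfies
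\begin{equation}\label{7.1}
|\xi(z)|/w_z=|\xi(u)|/(1-w_u),
\end{equation}
and $1-w_u>w_u$. The minimal blocks are the leaves and the cycles into which no other variable points. Their groups $K_Y$ are cyclic, of order $a$ for a leaf and of order $\geq3$ for a cycle. Each nontrivial element of $K_Y$ moves all of $Y$. So $K_Y\cap G=1$ by (A2) and (A3).

By the Lemmas \ref{t6.2} and \ref{t6.3}, $G$ has an involution $\iota$, and for every choice of pointers the set $X$ of variables moved by $\iota$ consists of leaves with exponent 2. Moreover
\begin{equation}\label{7.2}
|X|\geq2,\qquad\zeta(\iota)=(-1)^{|X|-1}.
\end{equation}
So no element of $X$ is a pointer, and each $y\in X$ forms a hook with each of its pointers. As $w_y>1/4$, an admissible monomial has total degree 0 or 2 in $X$. A subgroup which fixes an element of $X$ has odd order.

\medskip
{\bf Step 2: Towers.} Consider disjoint hooks $(y_0,x_0),\dots,(y_k,x_k)$ with exponents $a_i$, where only $y_0$ lies in $X$. Let $R_i$ be the set of variables outside the hooks $0,\dots,i$, and put $R:=R_k$. For $i\geq1$ let $G_i$ be the group of elements which fix $x_i$ and whose order divides a power of $a_i$. It acts on $y_i$ with image $\mu_{a_i}$. The hooks form a {\it tower} if, for each $i\geq1$, the stabilizer of $R_i\cup\{x_i\}$ contains $G_i$ and lies in $\ker\zeta$. The tower is {\it stuck} if some $z\in R$ has no pointer in $R$.

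We claim that a tower which is not stuck can be extended. First observe that an $r$-group, for an odd prime $r$, which fixes $x_i$ and moves $y_i$ lies in $G_i$. So an $r$-group which moves a variable in $R\cup\{x_k\}$ moves both or none of the variables of each hook.

The stabilizer of $R$ has odd order. By the observation and (A2), it fixes $x_k$. So it lies in $\ker\zeta$; for $k=0$ it is trivial by (A3). Thus $\zeta$ is a character of the image $\overline G$ of $G$ on $\C^R$. Choose pointers inside $R$. By \eqref{7.2}, Lemma \ref{t6.3} (ii) and Lemma \ref{t6.2}, some minimal block has $K_Y\subset\ker\zeta\subset\overline G$. By the observation and (A2), $Y$ is not a cycle. By \eqref{7.2}, it is not a leaf in $X$. So it is another leaf, and with its pointer it extends the tower.

Hence each hook $(y_0,x_0)$ with $y_0\in X$ starts a stuck tower. If $k\geq1$, then $G_1$ moves exactly $y_1,x_0,y_0$, and it acts faithfully on $y_1$ and on $x_0$. This follows from (A2) and (A3).

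\medskip
{\bf Step 3: A mixed monomial.} Let the tower be stuck at $z$. We build a set $J$, starting with $\{z\}$. We add $y_i$ only together with a monomial $q_i$ in the previous set $J$ such that $q_ix_i$ is admissible and all exponents of variables in $X$ are even. At each stage the following holds.
\begin{itemize}
\item[(J1)] If $i\geq1$ and $y_i\notin J$, then $G_i$ fixes $J$.
\item[(J2)] Let $J_0$ be an earlier stage. Let $q$ be a monomial in $J$ with even exponent of $y_0$, fixed by all $G_i$ with $y_i\in J-J_0$. Then $q$ has the degree of a monomial in $J_0$.
\end{itemize}
For (J1), let $y_{i'}$ be the first variable in $J$ moved by $G_i$. Then $G_i$ fixes $x_{i'}$, and $1\leq i'<i$. A Sylow subgroup of $G_i$ which moves $y_{i'}$ lies in $G_{i'}$ and so fixes $y_i$. This is impossible. For (J2), consider the variable $y_i$ of $q$ which was added last. By (J1), or by parity if $i=0$, its exponent is divisible by $a_i$. Replace $y_i^{a_i}$ by $q_i$ and repeat.

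By (K) there is an admissible monomial $qv$ with $q$ in $J$, where $v$ is none of the $x_i$ with $y_i\in J$. Suppose that $qv$ does not contain two different variables of $X$. If $v\in J\cup R$, then (J2) gives a pointer of $z$ in $R$. If $v=y_i\notin J$, then (J1) or invariance under $\iota$ is violated. So $v=x_i$ for some $i$, and we add $y_i$.

The construction ends with a monomial $qv$ which contains two different variables of $X$. If $v\in J$, we include it in $q$ and set $v:=1$. There are three cases.
\begin{itemize}
\item[(I)] $z\in X$, and $zy_0$ divides $q$.
\item[(II)] $v\in X\cap R$.
\item[(III)] $v=y_0\notin J$. Then $z\in X$ and $k\geq1$.
\end{itemize}
In case (II) write $y':=v$, and let $x'$ be a pointer of $y'$. By (J2) for $q^2$,
\begin{equation}\label{7.3}
b\cdot\deg z=\one+\deg x'\qquad\text{for some }b\in\N .
\end{equation}

{\bf Step 4: An exchange of monomials.} Suppose that $z$ divides $q$. Going backwards through $J$, discard each $y_i$ which occurs neither in $q$ nor in a retained $q_{i'}$. Let $B$ consist of $z$ and the retained hooks. Let $\sigma$ consist of $qv$, the retained $y_i^{a_i}x_i$ and $q_ix_i$, and one pointer monomial for each variable outside $B$.

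A linear form $\xi$ on $\Q^B$ which kills the retained $y_i^{a_i}x_i$ and $q_ix_i$ is a multiple of
$$\lambda(z)=1,\qquad\lambda(y_i)=w_{y_i}/w_z,\qquad\lambda(x_i)=(w_{x_i}-1)/w_z .$$
If $\xi$ kills all of $\sigma$, then \eqref{7.1} gives $|\xi(u)|/w_u\leq|\xi(z)|/w_z$ outside $B$. As $q$ has weight $>1/2$, the equation $\xi(qv)=0$ forces $\xi=0$. So $\sigma$ is a basis.

Let $\emptyset\neq Y'\subset B$ meet at most $|Y'|$ of the first $|B|$ monomials. If it meets $q$, then it supports a nonzero multiple of $\lambda$, so $Y'=B$. Suppose that it does not meet $q$. Then $z\notin Y'$, and each hook gives at least as many monomials meeting $Y'$ as it has variables in $Y'$. A hook with only $x_i\in Y'$ gives one more. If there is no such hook, the last $y_i\in Y'$ gives one more, namely some $q_{i'}x_{i'}$. Both are impossible. So each block contains $B$ or is disjoint from it.

Therefore the minimal blocks are found as in Step 1, after contracting $B$ to one vertex which points to $v$. If $B$ lies in no minimal block, then Lemma \ref{t6.3} (i) applies. If it lies in a minimal block $Y$ with $|Y\cap X|=2$, replace $K_Y$ by its subgroup generated by the restriction of $\iota$ to $Y$. Then Lemma \ref{t6.3} (ii) applies because of \eqref{7.2}. Both contradict $\chi(\zeta)=0$ by Lemma \ref{t6.2}. So case (I) does not occur.

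In case (II) with $z\notin X$, we see that $B$ is a minimal block and that $y'$ lies in no minimal block. By Lemma \ref{t6.3} (i), each cyclic subgroup of $K_B$ lies in $G$. So $K_B\subset G$, and its order is odd, as it fixes $y'$. This order is the determinant $\lambda(q)\prod a_i$, taken over the retained hooks, with $\lambda(q)=b/2$ and $a_0=2$. Hence
\begin{equation}\label{7.4}
b\text{ is odd, and }\gamma:=\exp(4\pi i\lambda/b)\in K_B\subset G .
\end{equation}

{\bf Step 5: The hooks $(y',x')$ with $y'\in X$.} Call such a hook {\it regular} if it is not stuck as a tower with $k=0$. Then Step 2 gives a hook $(z',x)$ with odd exponent $a$ and $z'\notin X$. It also gives a group $G'$ of order $a$ which moves exactly $z',x',y'$ and is faithful on $x'$.

If the hook is stuck at some $z'$, then $x'$ is the only pointer of $z'$, say with exponent $a'$, and Step 3 ends in case (II). By (A1), $z'\notin X$ and $z'$ divides $q$. So \eqref{7.4} holds, with $b>a'$. Then $G':=\langle\gamma\rangle$ again moves exactly $z',x',y'$.

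\medskip
{\bf Step 6: Two inequalities.} Fix a stuck tower, with $k=0$ if possible. We will find a regular hook $(y',x')$, with data $z',x,a,G'$ as in Step 5, and a subgroup $K$ which fixes $x'$ and acts on $z'$ with image $\mu_b$, where $b\geq3$ is odd.

In case (II), take $y',x',b$ from \eqref{7.3}. Here $z\neq x'$, as $z$ is not its own pointer. By \eqref{7.3}, $G'$ moves $z$. So $z=z'\notin X$. If the hook were not regular, $x'$ would be a pointer of $z$ and thus some $x_i$, and $G'$ would move $y_i$. So it is regular. As all $G_i$ fix $x'$, it is not in $J$. As $G'$ moves $q$, the variable $z$ divides $q$. Take $K:=\langle\gamma\rangle$.

In case (III) all hooks in Step 5 are regular. The variable $z$ had a pointer in $R_{k-1}$, which must be $x_k$. Take $(y',x'):=(z,x_k)$. Then $z'=y_k$. Take $K:=G_k$ and $b:=a_k$. Here $x_k$ is the only pointer of $z$, so $y_k$ was added to $J$ first. The group $G_1$ moves $q$, and by (A3) each $G_i$ moves some $y_{i'}$ with $i'<i$. So (J1) shows $y_1,\dots,y_k\in J$.

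In both cases $K\cap G'=1$. So $\gcd(a,b)=1$, and $K$ acts on $x$ with image $\mu_b$. We claim
\begin{equation}\label{7.5}
w_{x'}\leq1/a,\qquad w_x\leq1/b,
\end{equation}
with equality only if $x'^a$, respectively $x^b$, is admissible. The variable $z'$ is not a pointer of $x'$, as $K$ fixes $x'$. So invariance of a pointer monomial of $x'$ under $G'$ gives the first claim.

Let $u$ be a pointer of $x$. If $K$ fixes $u$, then $w_x<1/b$. Suppose that $K$ moves $u$. Since $u\notin X$, and since $u$ is fixed by $G'$ and by each $G_i$ which fixes $z'$, it is some $x_i$. In case (III) with $k=1$, both $u$ and $x$ are $x_0$. In case (III) with $k\geq2$, we have $i\geq1$, because $G_1$ fixes $z'$. Here and in case (II), $y_i\in J$. By (J2), $q_i$ has the degree of a power of $z'$. (In case (III) take $J_0=\{z,y_k\}$ and replace $z^2$ by $y_k^{a_k}$.) The exponent is divisible by $a$, and so it is $a$ by (A1). In all cases $\deg u=\deg x$. Thus a power of $x$ is admissible, and its exponent is divisible by $b$. This proves \eqref{7.5}.

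\medskip
{\bf Step 7: The contradiction.} In case (III), $(b-a)w_{z'}=w_x-w_{x'}$. But $|b-a|\geq2$ and $2w_{z'}>\max(1/a,1/b)$. This contradicts \eqref{7.5}.

In case (II), \eqref{7.3} gives $b\geq a+2$ and
$$1+\frac1a\geq1+w_{x'}=\frac{b(1-w_x)}a\geq\frac{b-1}a .$$
So $b=a+2$, and $x^b$ and $x'^a$ are admissible. If $k=0$, the variables moved by $KG'$ form an exceptional family, against (A2).

Let $k\geq1$. Invariance under $G_1$ shows that $zy_0y_1$ divides $q$. The weight of $q$ is $\frac12+\frac1{2a}$, and $w_z=\frac1{2a}+\frac1{2b}$. Therefore
\begin{equation}\label{7.6}
w_{x_0}\geq1/b+2w_{y_1}>1/b+1/a_1 .
\end{equation}
Let $x_0^cu$ be admissible. If $u\neq y_1$, then invariance under $G_1$ gives $w_{x_0}\leq1/a_1$. If $u=y_1$, then invariance under $\gamma$ shows that
$$\lambda(x_0^cy_1)/b=(1-c)a/(a+1)$$
lies in $\frac12\Z$. By induction along $J$, the values of $\lambda$ on $B-\{y_0\}$ have odd denominators. So this number is an integer. Then $c\geq b$ and $w_{x_0}<1/b$. Both possibilities contradict \eqref{7.6}. \hfill$\Box$

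\section{Square roots, and the proof of Theorem \ref{t1.3} (a)}\label{c8}

\noindent
In a decomposition as in Theorem \ref{t7.3}, a {\it piece} is either a hook $(y,x)$ or one member $y$ of a full family. Put $t:=t_y$. Put $t':=t_x$ for a hook, and $t':=1$ otherwise.

\begin{lemma}\label{t8.1}
Suppose $\chi(\zeta)=0$. Let $l=v_2(m)$, and fix a piece.

(a) Either $\chi$ vanishes on $\zeta\mu_t$, or the following two statements hold.
\begin{itemize}
\item[(i)] Each $p^{v_p(m)}$ which divides $t$ also divides $t'$, with the possible exception of $2^l$ if $v_2(t')=l-1$.
\item[(ii)] For $\eta\in\mu_t-\mu_{t'}$, the value $\chi(\zeta\eta)$ depends only on the order of $\eta$. For a hook it is constant.
\end{itemize}

(b) If $k\mid m$ is essential and $m\bs k$ divides $t$, but not $t'$, then $\nu(m,k)=0$.
\end{lemma}

{\bf Proof:} (a) Write $\chi=\chi'\chi''$, where $\chi'$ is the class of the hook or of the full family. Both factors are Galois invariant and have coefficients of one sign. So $\chi''(\zeta\eta)=0$ whenever $\chi'(\eta)\neq0$.

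For a full family, let $t_0$ be the least common multiple of its orders. Either $\chi''$ vanishes on $\zeta\mu_{t_0}$, and then so does $\chi$. Or it is nonzero at exactly one point of this coset. That point is $\pm\zeta$, and it has no other conjugate in the coset. So the order of $\zeta^2$ is prime to $t_0$. This gives (i) and (ii).

For a hook and $\eta\in\mu_t-\mu_{t'}$ we get
$$\chi(\zeta\eta)=(w_xt')^{-1}\sum_{\eta'\in\mu_{t'}}\chi''(\zeta\eta'),$$
which is constant. If (i) fails at $p$, then a change of the $p$-component turns each element of $\zeta\mu_{t'}$ into a conjugate in $\zeta(\mu_t-\mu_{t'})$. Then $\chi$ is constant on $\zeta\mu_t$, and so it is 0 there.

(b) With the M\"obius function $\mu$, we have $\nu(m,k)=\sum\mu(k')\chi(kk')$, summed over the squarefree divisors $k'$ of $m/k$. Each $kk'$ is the order of an element of $\zeta\mu_t$. If $\chi$ does not vanish on this coset, then $v_2(t')=l-1$ by (i), and $v_2(k)\leq l-2$. So the piece is a hook, and these elements lie in $\zeta(\mu_t-\mu_{t'})$. By (ii) the sum is 0. \hfill$\Box$

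\medskip
For a prime number $r$ let $\pi_{\leq r}:\CC\to\CC$ be induced by the projection of $\Z/d\Z$ onto the product of its Sylow subgroups for the primes $\leq r$. Define $\pi_{<r}$ in the same way. Put $r^*:=r$ for odd $r$, and $2^*:=4$. Let $W_r$ be the set of those $j$ with $r^*\mid t_j$ for which the residue of $s_j$ modulo $r^*$ lies between 0 and $r^*/2$.

\begin{theorem}\label{t8.2}
The following map satisfies \eqref{5.2} with $c=1$:
$$P(m):=\prod_r\prod_{j\in W_r}\frac{\pi_{\leq r}\rho_j(m)}{\pi_{<r}\rho_j(m)} .$$
\end{theorem}

{\bf Proof:} As $P_e$ is the same map for $f_e$, we can take $e=d$. Suppose $\chi(m)=0$. Let $\Theta$ be the homomorphism on $\CC$ which records the absolute value at $\zeta$ modulo $\Q^*$, and the numbers $\kappa_{m,k}$ for essential $k$. We must show $\Theta(P(m))^2=\Theta(\rho(m))$. We define $\rho_j$ and membership in $W_r$ by the same rules for the auxiliary degrees in Theorem \ref{t7.3}.

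\medskip
{\bf Claim:} For each piece and each $r$, $\Theta(\pi_{\leq r}\rho_y(m))=\Theta(\pi_{\leq r}\rho_x(m))$. Here $\rho_x:=1$ if the piece is not a hook.

\medskip
By Lemma \ref{t8.1} (b), the essential $\kappa_{m,k}$ vanish on $\rho_y(m)/\rho_x(m)$. This property is preserved by $\pi_{\leq r}$. For the values, let $\xi\in\mu_{\lcm(t_j,h)}$. Then $\mu_{t_j}\cap\xi\mu_h$ is a coset of $\mu_{\gcd(t_j,h)}$. The product of $1-\eta^{1/s_j}$ over its elements $\eta\neq1$ is $\doteq[i(j,h)](\xi)$. Therefore
$$(\pi_{\leq r}\rho_j(m))(\zeta)\doteq\prod_{\eta\in\mu_{t_j}-\{1\}}(1-\eta^{1/s_j})^{\chi(\zeta_j/\eta)} .$$
Here $\zeta_j\in\zeta\mu_{t_j}$ arises from $\zeta$ by deleting the $p$-components with $p>r$ and $p^{v_p(m)}\mid t_j$. If $\chi$ vanishes on $\zeta\mu_t$, these products are 1 for $y$ and $x$. Otherwise Lemma \ref{t8.1} (a)(i) gives $\zeta_y=\zeta_x\in\zeta\mu_{t'}$, where $\zeta_x:=\zeta$ if the piece is not a hook. By (ii), the factors with $\eta\notin\mu_{t'}$ have a rational product. The other factors for $y$ and $x$ are complex conjugate, because $s_y\equiv-s_x\bmod t'$. This proves the claim.

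\medskip
Put $z_r(j):=\Theta(\pi_{\leq r}\rho_j(m)/\pi_{<r}\rho_j(m))$, so that $\Theta(\rho(m))=\prod_{r,j}z_r(j)$. If $r^*\nmid t_j$, then $z_r(j)=1$. Indeed, for odd $r$ the symbols in $\rho_j(m)$ do not depend on the $r$-component of $\zeta$. For $r=2$, their images $[i]$ under $\pi_{\leq2}$ have $\zeta^i=\pm1$.

By the claim, $z_r$ is 1 on the members of full families, and it has equal values on the two members of a hook. It also has equal values on a dual pair, where the numbers $i(j,h)$ are opposite modulo $m$. If such a common value is not 1, then $r^*$ divides both orders, and exactly one of the two members lies in $W_r$. Hence $\prod_jz_r(j)=\prod_{j\in W_r}z_r(j)^2$. \hfill$\Box$

\medskip
{\bf Proof of Theorem \ref{t1.3} (a):} Take $P$ from Theorem \ref{t8.2} and $E$ from Theorem \ref{t5.2}. It remains to give $P$ the numbers $\kappa_{m,k}$ of $Q$ without changing the torsions which it represents.

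For $h\mid d$ let $i_h\in\Z/d\Z$ have the component $p^{v_p(h)}$ at each $p$. Let $i_h'$ have the same components at odd $p$, and the component 0 at $p=2$. Define an endomorphism $F$ of $\CC$ by
$$F[i]:=[i_h]\,[i_h']\,[2i_h']^{-1},\qquad h=\gcd(i,d).$$
It preserves all $\kappa_{m,k}$. The value $(F[i])(\zeta)$ depends only on $k=\gcd(i,m)$. It is rational if $k$ is not essential: for $k=m$ it is 1, and for $v_2(k)=v_2(m)-1$ we have $\zeta^{i_h}=-\zeta^{i_h'}$.

Let $e$ be as in \eqref{2.1}, let $\chi_e(m)=0$, and let $k\mid m$ be essential. With $N':=\lceil N/2\rceil$,
$$\kappa_{m,k}(Q_e(m))=N'_e(m\bs k)\,\nu_e(m,k),\qquad
\kappa_{m,k}(P_e(m))=\tfrac12N_e(m\bs k)\,\nu_e(m,k).$$
If $N_e(m\bs k)$ is even, these numbers agree by \eqref{2.1}. If it is odd, then some piece for $f_e$ has $(m\bs k)\mid t$ and $(m\bs k)\nmid t'$, and both numbers are 0 by Lemma \ref{t8.1} (b). So $F(Q_e(m)/P_e(m))$ has a rational value at $\zeta$.

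Put $P':=P\cdot F(Q/P)$. Then $P'(m)$ and $Q(m)$ have the same numbers $\kappa_{m,k}$, and for $e,m$ as above
$$\tau_e(\zeta)\doteq P'_e(m)(\zeta)\,E_e(m)(\zeta).$$
For $m\in S$ define $b_m$ by
$$b_m^\varepsilon:=\delta(\zeta)\big/\bigl(P'(m)(\zeta)\,E(m)(\zeta)\bigr).$$
Let $\LL\subset S$ be a maximal $p$-line. By \eqref{2.1} and Theorem \ref{t4.3} (b),
$$b_m^\varepsilon\doteq\frac{Q(m^*)(\zeta)}{P'(m^*)(\zeta)\,E(m^*)(\zeta)}\cdot\lambda(\zeta)^\varepsilon\qquad\text{for }m\in\LL .$$
By Lemma \ref{t4.2}, the fraction is a unit on $\LL$ up to rational factors. This is condition (ii) of Lemma \ref{t3.1}. Condition (i) is Theorem \ref{t4.3} (a). \hfill$\Box$

\section{Consequences and an open question}\label{c9}

\begin{remarks}
(i) In the situation of Theorem \ref{t1.3} (a), the $\Z[g]$-module $H_{Mil}$ is determined by the pairs $(w_j,t_j)$, through the product formula at the beginning of section \ref{c7}.

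(ii) The theorem gives ${\rm coker}(g-1)\cong\bigoplus_i\Z/p_i(1)\Z$. For the monodromy and $n\geq3$, this cokernel is the homology of the link in degree $n-2$. So Orlik's second conjecture \cite[Conjecture 3.2]{Or72} follows, as explained in \cite[Lemma 13.3]{HM22a}.

(iii) The exceptional families occur. For odd $a\geq3$, consider the polynomial
$$x^{a+2}+x'^a+xz^a+xy^2+x'y'^2+c\,zyy'$$
with generic $c$, and let $g$ be the product of $x_j\mapsto e^{2\pi iw_j}x_j$ with the sign change of $y$ and $y'$. For the monodromy alone they cannot occur, because the weights of $y$ and $y'$ have odd denominators.
\end{remarks}

\begin{remarks}
(i) We do not know whether the doubling in Theorem \ref{t1.3} (b) can be omitted for all isolated hypersurface singularities. By the sections \ref{c3} to \ref{c5}, the only obstructions are the classes of the invertible modules $L_S$, and these have order at most 2.

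(ii) Theorem \ref{t7.3} has no direct analogue there. Let $p,q,r$ be different odd prime numbers. The singularity $xyz+x^{qr}+y^{pr}+z^{pq}$ has a diagonal symmetry of order $pqr$, none of whose powers is a reflection. Its class is $\chi=1-\Lambda_{qr}-\Lambda_{pr}-\Lambda_{pq}$, so it has no eigenvalue of order $pqr$.
\end{remarks}

\begin{thebibliography}{GZK89}
\bibitem[Br66]{Br66} E. Brieskorn: Beispiele zur Differentialtopologie von Singularit\"aten. Invent. Math. {\bf 2} (1966), 1--14.
\bibitem[Co82]{Co82} B.G. Cooper: On the monodromy at isolated singularities of weighted homogeneous polynomials. Trans. Amer. Math. Soc. {\bf 269} (1982), 149--166.
\bibitem[GZK89]{GZK89} I.M. Gelfand, A.V. Zelevinsky, M.M. Kapranov: Hypergeometric functions and toral manifolds. Funct. Anal. Appl. {\bf 23} (1989), 94--106.
\bibitem[HK12]{HK12} C. Hertling, R. Kurbel: On the classification of quasihomogeneous singularities. J. Singul. {\bf 4} (2012), 131--153.
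\bibitem[HM22a]{HM22a} C. Hertling, M. Mase: The integral monodromy of isolated quasihomogeneous singularities. Algebra Number Theory {\bf 16} (2022), 955--1024. Numbering as in arXiv:2009.08053.
\bibitem[HM22b]{HM22b} C. Hertling, M. Mase: The integral monodromy of the cycle type singularities. J. Singul. {\bf 25} (2022), 268--298.
\bibitem[Il78]{Il78} S. Illman: Smooth equivariant triangulations of $G$-manifolds for $G$ a finite group. Math. Ann. {\bf 233} (1978), 199--220.
\bibitem[Ja68]{Ja68} H. Jacobinski: Genera and decompositions of lattices over orders. Acta Math. {\bf 121} (1968), 1--29.
\bibitem[Ko76]{Ko76} A.G. Kouchnirenko: Poly\`edres de Newton et nombres de Milnor. Invent. Math. {\bf 32} (1976), 1--31.
\bibitem[KS92]{KS92} M. Kreuzer, H. Skarke: On the classification of quasihomogeneous functions. Comm. Math. Phys. {\bf 150} (1992), 137--147.
\bibitem[L\"u93]{Lu93} W. L\"uck: Analytic and topological torsion for manifolds with boundary and symmetry. J. Differential Geom. {\bf 37} (1993), 263--322.
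\bibitem[Mi62]{Mi62} J. Milnor: A duality theorem for Reidemeister torsion. Ann. of Math. {\bf 76} (1962), 137--147.
\bibitem[Mi66]{Mi66} J. Milnor: Whitehead torsion. Bull. Amer. Math. Soc. {\bf 72} (1966), 358--426.
\bibitem[Mi68]{Mi68} J. Milnor: Singular points of complex hypersurfaces. Ann. of Math. Studies {\bf 61}, Princeton University Press, 1968.
\bibitem[MO70]{MO70} J. Milnor, P. Orlik: Isolated singularities defined by weighted homogeneous polynomials. Topology {\bf 9} (1970), 385--393.
\bibitem[Or72]{Or72} P. Orlik: On the homology of weighted homogeneous manifolds. In: Lecture Notes in Math. {\bf 298}, Springer, 1972, 260--269.
\bibitem[OR77]{OR77} P. Orlik, R. Randell: The monodromy of weighted homogeneous singularities. Invent. Math. {\bf 39} (1977), 199--211.
\bibitem[Sw60]{Sw60} R.G. Swan: Periodic resolutions for finite groups. Ann. of Math. {\bf 72} (1960), 267--291.
\bibitem[Wa80]{Wa80} C.T.C. Wall: A note on symmetry of singularities. Bull. London Math. Soc. {\bf 12} (1980), 169--175.
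\end{thebibliography}

\end{document}
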